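# Infinite homotopy stable classes that survive stabilisation

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $q\ge 2$ and $s\ge 0$, we construct infinitely many closed, smooth, stably diffeomorphic $2q$-manifolds that remain pairwise not homotopy equivalent after connected sum with $s$ copies of $S^q\times S^q$. Such families occur in the stable class of every stabilisation of one fixed manifold. Thus in each even dimension, including dimension four, there is a finitely presented group for which cancellation has no stable range. We also obtain examples with free abelian fundamental group, and infinite homotopy stable classes with fundamental group $\mathbb Z$ in dimensions $4k+2\ge 10$.

## Chapter 1. Introduction

Fix $q\ge2$ and write $W_g$ for the connected sum of $g$ copies of $S^q\times S^q$. Closed smooth $2q$-manifolds $M$ and $N$ are called *stably diffeomorphic* when $M\#W_g\cong N\#W_g$ for some $g$. Kreck's modified surgery [Kr] translates this relation into bordism. The homotopy information that it forgets is recorded by the *homotopy stable class*
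$$\mathcal S^{\rm st}_h(M)=\{N\mid N\text{ is stably diffeomorphic to }M\}/\text{homotopy equivalence}.$$

Kreck and Schafer [KS] found nontrivial homotopy stable classes among boundaries of thickenings. Conway, Crowley, Powell and Sixt [CCPS, Theorem 1.1] constructed infinite ones in dimensions $4k\ge8$, with fundamental group $\mathbb Z$ and hyperbolic equivariant intersection forms. In dimension four, Conway, Crowley and Powell [CCP] gave infinite families of topological manifolds with boundary, and Hambleton and Nicholson [HaN] gave arbitrarily large finite families of closed smooth manifolds. Hofmann and Nicholson [HoN, Theorem A] recently found an infinite family of closed smooth 4-manifolds, with fundamental group $(\mathbb Z/4)^4*\mathbb Z$.

The families of [CCPS] and [HoN] each collapse to one diffeomorphism type after a single stabilisation. For some groups a collapse is forced. Hambleton and Kreck [HK] proved that one stabilisation suffices, up to homeomorphism, for closed oriented 4-manifolds with finite fundamental group. For infinite polycyclic-by-finite groups of Hirsch length $h$, and $q\ne3,7$, Crowley and Sixt [CS, Theorem 1.1] proved that $h+3$ stabilisations suffice up to $s$-cobordism.

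### 1.1. Manifolds that remain distinct after stabilisation

Our main theorem says that in general an infinite homotopy stable class can survive any prescribed number of stabilisations, however many summands $S^q\times S^q$ are already present. It involves an absolute constant $c\ge0$, defined in Construction 5.1. Put $c_2=c$, and $c_q=0$ for $q\ge3$.

**Theorem 1.1.** *Let $q\ge2$ and $s\ge0$. There is a closed, stably parallelisable, smooth $2q$-manifold $M$ with the following property. For every $g\ge0$ there are closed, stably parallelisable, smooth manifolds $\{M_g^d\}_{d=0}^\infty$, with $M_g^0=M\#W_g$, such that:*

1. *the manifolds $M_g^d\#W_s$, for $d\ge0$, are pairwise not homotopy equivalent;*
2. *the manifolds $M_g^d\#W_{s+1+c_q}$, for $d\ge0$, are all diffeomorphic;*
3. *each $M_g^d$ has hyperbolic intersection form and, if $q\ge4$, hyperbolic equivariant intersection form.*

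*For $q\ge3$, the group $\pi_1(M)$ is independent of $q$ and $s$.*

In particular $\mathcal S^{\rm st}_h(M\#W_g)$ is infinite for every $g$. For $q\ge3$, any two members of a family need exactly $s+1$ stabilisations to become diffeomorphic.

Nicholson [Ni, §1.4] records the following problem, whose smooth version he attributes to Kreck and Crowley. Given $k\ge1$, can cancellation fail for closed smooth 4-manifolds at *level* $k$, meaning with Euler characteristic at least $2k$ above the stable minimum? Theorem 1.1 answers it for all $k$ with a single group.

**Corollary 1.2.** *There is a finitely presented group over which cancellation for closed smooth 4-manifolds fails at every level, whether up to diffeomorphism, homeomorphism or homotopy equivalence. Moreover, no fixed number of stabilisations makes all pairs of stably diffeomorphic closed 4-manifolds homotopy equivalent.*

We do not compute $c$, and we make no claim about equivariant intersection forms in dimensions 4 and 6.

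### 1.2. Abelian fundamental groups

The groups in Theorem 1.1 come from Higman's embedding theorem. For a single family with $q\ge3$, free abelian groups suffice. This shows that the Crowley–Sixt bound has the correct, linear, order of growth.

**Theorem 1.3.** *Let $q\ge3$ and $s\ge0$. There are closed, stably parallelisable $2q$-manifolds $\{M^d\}_{d=0}^\infty$ with fundamental group $\mathbb Z^{2s+10}$ such that the $M^d\#W_s$ are pairwise not homotopy equivalent, while the $M^d\#W_{s+1}$ are all diffeomorphic. For $q\ge4$ their equivariant intersection forms are hyperbolic.*

We also extend [CCPS, Theorem 1.1], with its original fundamental group, to dimensions $4k+2\ge10$.

**Theorem 1.4.** *Let $q\ge5$ and let $p$ be an odd prime. There are closed, stably parallelisable $2q$-manifolds $\{M^d\}_{d=0}^\infty$, pairwise not homotopy equivalent, with $\pi_1\cong\mathbb Z$, with $H_2\cong\mathbb Z/2p$, and with hyperbolic ordinary and equivariant intersection forms. The $M^d\#W_1$ are all diffeomorphic. The manifold $M^d$ is homotopy equivalent to some $N\#(S^1\times S^{2q-1})$ exactly when $d=0$.*

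### 1.3. The invariant and its antecedents

Over a disc of unitary representations, the twisted cohomology of a $q$-complex can form a vector bundle while the subspace of classes vanishing on spheres jumps in dimension along the boundary. This gives a map from the boundary sphere to a Grassmannian. We show that the boundary of a thickening remembers its homotopy class. We then realise all multiples of a class of infinite order by changing the generators of a module.

Several ingredients are borrowed.

- Boundaries of thickenings are used as in [KS, HaN, HoN].
- The subspace above is a fibrewise version of the Postnikov primitive embedding of [CCPS], and is related to Metzler's bias [Me].
- The signature bundles of a family of flat bundles go back to Lusztig [Lu].
- Detecting unimodular rows topologically goes back to Swan [Sw].
- Generating tuples that stay inequivalent under stabilisation were studied by Evans [Ev].
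- Our way of treating all matrix sizes at once imitates B. H. Neumann's groups [Ne].
- Theorem 1.4 adapts the Chinese remainder units of [CCPS, Chapter 5]. Determinants of the form $u/\bar u$ also appear in [HoN].

**Organisation.** Chapter 2 treats thickenings and Chapter 3 develops the invariant. Chapter 4 supplies the algebra. Theorem 1.1 is proved in Chapter 5, and Theorems 1.3 and 1.4 in Chapter 6.

**Conventions.** Manifolds are smooth, connected and oriented. Homotopy equivalences may reverse orientation and may induce any isomorphism of fundamental groups. Modules are left modules, and group rings carry the involution $\bar x=x^{-1}$ on group elements. We set $\varepsilon=(-1)^q$.

## Chapter 2. Boundaries of thickenings

This chapter recalls how complexes give rise to stably diffeomorphic manifolds, and determines the intersection forms that we need.

### 2.1. Handles and stable diffeomorphisms

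**Construction 2.1.** Let $B$ be a finite complex of dimension at most $q$ with one vertex. We build a stably framed $(2q+1)$-manifold $T(B)\simeq B$, a *thickening*, with one handle for each cell.

At every stage, the handlebody $T$ is obtained up to homotopy from $\partial T$ by attaching cells of dimension at least $q+1$. By general position, the attaching maps of the next $i$-cells, $i\le q$, are therefore represented by disjoint embeddings in $\partial T$, uniquely up to isotopy. Their normal bundles have rank $2q-i+1>i$. Each thus has a unique framing, up to homotopy, for which the stable framing extends over the handle.

Now fix $T(B)$. For a tuple $\alpha$ of elements of $\pi_{q-1}(B)$, let $X(\alpha)$ be the result of attaching $q$-cells along $\alpha$. Let $T(\alpha)$ be obtained from $T(B)$ by attaching the corresponding handles, and put $M(\alpha)=\partial T(\alpha)$. This closed manifold is stably parallelisable and has the same fundamental group as $X(\alpha)$.

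**Lemma 2.2.** *If the entries of $\beta=(\beta_1,\dots,\beta_l)$ are null-homotopic in $X(\alpha)$, then $X(\alpha,\beta)\simeq X(\alpha)\vee\bigvee_lS^q$ relative to $B$, and $M(\alpha,\beta)\cong M(\alpha)\#W_l$.*

*Proof.* The first claim is immediate. The new attaching spheres are null-homotopic in $\partial T(\alpha)$, so they are isotopic to standard spheres in disjoint discs. Hence $T(\alpha,\beta)$ is the boundary connected sum of $T(\alpha)$ with $l$ linear $D^{q+1}$-bundles over $S^q$. These bundles are stably trivial, since $T(\alpha,\beta)$ is stably parallelisable. As their rank exceeds $q$, they are trivial. ∎

**Construction 2.3.** For $q=2,3$, let $C=S^{q-1}$ and let $\omega\in\pi_{q-1}(C)$ be a generator. For $q\ge4$, let $C=S^2\vee S^{q-2}$ and let $\omega$ be the Whitehead product of the two inclusions. In all cases $\omega$ has infinite order.

If $q\ge3$ and $Y$ is a connected complex, then $\omega$ generates a free $\mathbb Z[\pi_1Y]$-submodule of $\pi_{q-1}(Y\vee C)$. Indeed, retracting the universal cover onto one copy of $C$ detects the corresponding coefficient of a group ring element.

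### 2.2. Intersection forms

**Lemma 2.4.** *The intersection form of $M=M(\alpha)$, modulo torsion, is hyperbolic. If $\dim B\le q-2$ and $\pi=\pi_1(B)$, then $H_q(M;\mathbb Z\pi)$ is free, and has a hyperbolic basis of which one half consists of the belt spheres of the $q$-handles.*

*Proof.* In a stably parallelisable $2q$-manifold, every middle-dimensional homology class has even self-intersection. For closed manifolds this follows from the Wu formula. In general, double a compact codimension zero submanifold carrying the class. Since $M$ bounds, its form is either skew-symmetric, or even with signature zero. It is therefore hyperbolic.

Suppose that $\dim B\le q-2$, and put $T=T(\alpha)$. There are no $(q-1)$-handles. With $\mathbb Z\pi$ coefficients, duality gives an exact sequence
$$0\to H_{q+1}(T,M)\to H_q(M)\to H_q(T)\to0,$$
whose outer terms are free on the cocores and the cores. So $H_q(M)$ has a basis $\{x_i,y_i\}$, where the $y_i$ are belt spheres, with $\lambda(y_i,y_j)=0$ and $\lambda(y_i,x_j)=\delta_{ij}$.

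We claim that each $\lambda(x,x)$ has the form $\theta+\varepsilon\bar\theta$. Only the coefficients $x\cdot\gamma x$ with $\gamma^2=1$ need checking. They vanish for $q$ odd. For $q$ even, $x\cdot x$ is even by the first paragraph applied to $\widetilde M$. If $\gamma$ has order two, the image of $x$ in $\widetilde M/\langle\gamma\rangle$ has self-intersection $x\cdot x+x\cdot\gamma x$, which is also even. This proves the claim.

We can thus write $\lambda(x_i,x_j)=\theta_{ij}+\varepsilon\bar\theta_{ji}$. Replacing $x_i$ by $x_i-\sum_j\theta_{ij}y_j$ gives a hyperbolic basis. ∎

## Chapter 3. Families of unitary representations

In Section 3.1 we define an invariant of complexes. In Section 3.2 we prove that it depends only on the homotopy type of the boundary of a thickening.

### 3.1. The Grassmann subgroup

Let $X$ be a finite connected complex with fundamental group $\pi$, and let $V$ be a finite-dimensional unitary representation of $\pi$. Define
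$$A(X;V)=\{\xi\in H^q(X;V)\mid f^*\xi=0\text{ for all }f\colon S^q\to X\}.$$
Homotopy equivalences preserve this subspace.

**Lemma 3.1.** *Let $q\ge3$ and $\dim B<q$. Let $J\subseteq\pi_{q-1}(B)$ be the submodule generated by $\alpha=(\alpha_1,\dots,\alpha_L)$. A cochain in $C^q(X(\alpha);V)=V^L$ represents an element of $A(X(\alpha);V)$ if and only if it equals $(\phi(\alpha_i))_i$ for some $\phi\in\operatorname{Hom}_{\mathbb Z\pi}(J,V)$.*

*Proof.* Put $X=X(\alpha)$. A cochain is a homomorphism $\pi_q(X,B)=(\mathbb Z\pi)^L\to V$. By the exact sequence of the pair, it vanishes on the image of $\pi_q(X)$ exactly when it factors through $J$. ∎

Let $D=D^{2n}$. A *family* is a continuous map $\rho\colon D\to\operatorname{Hom}(\pi,U(m))$. We write $V_z$ for $\mathbb C^m$ with the action $\rho_z$.

Suppose that every $\dim H^i(X;V_z)$ is independent of $z$. The cellular coboundaries are then continuous matrices of constant rank. Hence the spaces $H^q(X;V_z)$ form a vector bundle $H^q(X;\rho)$ over $D$. Maps of complexes induce continuous maps of such bundles, since on chains they are given by matrices over the group ring.

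**Definition 3.2.** Fix integers $m,n,a,e$ and a characteristic subgroup $\kappa\le\pi$. For a $q$-complex $X$, a family $\rho$ is *admissible* if:

1. each $\rho_z$ is trivial on $\kappa$, and $H^0(X;V_z)=0$;
2. every $\dim H^i(X;V_z)$ is constant on $D$, and $\dim H^q(X;V_z)=e$;
3. $\dim A(X;V_z)=a$ for all $z\in\partial D$.

For such a family the spaces $A(X;V_z)$ form a subbundle over $\partial D$. Indeed, they are the common kernels of a set of continuous bundle maps. Finitely many of these cut out the kernel at a given point. By (3) and semicontinuity of rank, the same ones do so nearby.

A trivialisation of $H^q(X;\rho)$ over $D$ exists and is unique up to homotopy. The subbundle therefore determines a class
$$\eta(X,\rho)\in\pi_{2n-1}(\operatorname{Gr}_a(\mathbb C^e)).$$
Base points play no role, as the Grassmannian is simply connected. The *Grassmann subgroup* $\mathcal G(X)$ is the subgroup generated by the classes $\eta(X,\rho)$ of all admissible families.

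### 3.2. Homotopy invariance

**Theorem 3.3.** *Let $X$ and $X'$ be finite $q$-complexes with fundamental group $\pi$, and let $T$ and $T'$ be thickenings. If $\partial T\simeq\partial T'$, then $\mathcal G(X)=\mathcal G(X')$.*

*Proof.* Put $M=\partial T$ and $M'=\partial T'$. First fix a unitary representation $V$. Restriction $H^i(T;V)\to H^i(M;V)$ is bijective for $i<q$ and injective for $i=q$. Let $L\cong H^q(X;V)$ be its image in degree $q$.

The cup product and the inner product of $V$ give a nonsingular $\varepsilon$-hermitian form on $H^q(M;V)$. Multiplying by $\sqrt{-1}$ when $q$ is odd, we regard it as hermitian. The maps in the exact sequence
$$H^q(T;V)\to H^q(M;V)\to H^{q+1}(T,M;V)$$
are adjoint up to sign under duality, so $L=L^\perp$. By this and Poincaré duality, the twisted Betti numbers of $M$ and $X$ determine one another.

Next, restriction identifies $A(T;V)$ with $A(M;V)$. To see this, note that a class in $A(M;V)$ vanishes on the attaching maps of the $(q+1)$-cells of $(T,M)$, so it extends over $T$. The extension vanishes on spheres because $\pi_q(M)\to\pi_q(T)$ is onto.

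Let $f\colon M\to M'$ be a based homotopy equivalence, and let $\rho'$ be admissible for $X'$. Since $\kappa$ is characteristic, the preceding paragraphs show that $\rho=\rho'\circ f_*$ is admissible for $X$.

The bundle $E=H^q(M;\rho)$ carries a nonsingular hermitian form, which is continuous by the cochain formula for cup products. The map $f^*$ preserves the forms up to sign. Hence $E$ contains two lagrangian subbundles
$$L=H^q(X;\rho),\qquad L'=f^*H^q(X';\rho').$$
Over $z\in\partial D$, the distinguished subspace of each is the same subspace $A(M;V_z)\subseteq E_z$.

Choose an orthogonal splitting $E=E^+\oplus E^-$ into positive and negative definite subbundles. A lagrangian meets both summands trivially and has half the rank of $E$. It therefore projects isomorphically onto $E^+$. The composite $L'\cong E^+\cong L$ is a bundle isomorphism over all of $D$, and it is the identity on each $L_z\cap L'_z$. In particular it preserves $A(M;V_z)$.

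Thus $\eta(X',\rho')=\eta(X,\rho)$, and $\mathcal G(X')\subseteq\mathcal G(X)$. The reverse inclusion follows by symmetry. ∎

**Corollary 3.4.** *Assume that $\max(a,e-a)<n\le e$. Let $\{X_d\}_{d\ge0}$ be finite $q$-complexes with fundamental group $\pi$ and with the same admissible families. Suppose that for each admissible $\rho$ there are a map $\gamma_\rho\colon\partial D\to GL_e(\mathbb C)$, a subspace $A_0\subseteq\mathbb C^e$, and trivialisations of the bundles $H^q(X_d;\rho)$ in which*
$$A(X_d;V_z)=\gamma_\rho(z)^dA_0\qquad(z\in\partial D).$$
*If some $\gamma_\rho$ is not null-homotopic, then the boundaries of thickenings of the $X_d$ are pairwise not homotopy equivalent.*

*Proof.* The orbit map $p\colon GL_e(\mathbb C)\to\operatorname{Gr}_a(\mathbb C^e)$ of $A_0$ is independent of $A_0$ up to homotopy. Its fibre is homotopy equivalent to $U(a)\times U(e-a)$. The group $\pi_{2n-1}(U(j))$ is finite for $j<n$ and infinite cyclic for $j\ge n$. Hence $p_*$ is injective on $\pi_{2n-1}(GL_e(\mathbb C))\cong\mathbb Z$.

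Pointwise multiplication induces addition in this group, so $\eta(X_d,\rho)=d\,p_*[\gamma_\rho]$. It follows that $\mathcal G(X_1)$ is infinite cyclic and that $\mathcal G(X_d)=d\,\mathcal G(X_1)$. These subgroups are pairwise distinct, and Theorem 3.3 applies. ∎

## Chapter 4. Invertible matrices over a quotient of a group ring

This algebraic chapter constructs one finitely generated ring that has topologically essential invertible matrices of every size. We then place its free modules inside a finitely presented group.

### 4.1. Suslin matrices

We use Suslin's theorem [Su] in the following form: *if $(z_1,\dots,z_n)$ is a unimodular row over a commutative ring, then $(z_1^{(n-1)!},z_2,\dots,z_n)$ is the first row of an invertible matrix.*

Let $\mathcal O_n=\mathbb Z[z_1,\bar z_1,\dots,z_n,\bar z_n]$ be the polynomial ring in $2n$ variables, and put $f_n=\sum_j z_j\bar z_j-1$. We also view its elements as functions on $\mathbb C^n$.

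**Lemma 4.1.** *For $n\ge2$ there are matrices $\sigma_n,\sigma'_n\in M_n(\mathcal O_n)$, computable from $n$ and mutually inverse modulo $f_n$, such that*
$$\sigma_n\colon S^{2n-1}\to GL_n(\mathbb C)\subseteq GL_e(\mathbb C)$$
*is not null-homotopic for any $e\ge n$.*

*Proof.* Apply Suslin's theorem over $\mathcal O_n/(f_n)$, and lift the matrix and its inverse. Divisibility by $f_n$ is decidable, so an exhaustive search finds such a pair. The first row defines a map $S^{2n-1}\to\mathbb C^n\setminus\{0\}$ of degree $(n-1)!$, so $\sigma_n$ is essential in $GL_n(\mathbb C)$. The inclusion into $GL_e(\mathbb C)$ is an isomorphism on $\pi_{2n-1}$. ∎

For a hermitian matrix $P$ of operator norm at most one, put
$$u(P)=\tfrac12P+i\sqrt{1-\tfrac14P^2}.$$
This matrix is unitary, depends continuously on $P$, and satisfies $u(P)+u(P)^{-1}=P$. For any square matrix $z$, write $\operatorname{Re}z=(z+z^*)/2$ and $\operatorname{Im}z=(z-z^*)/2i$.

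### 4.2. One ring for all sizes

Let $F$ be the free group on $x_0,\dots,x_4$.

**Proposition 4.2.** *There is a recursively enumerable two-sided ideal $I\subseteq\mathbb ZF$ with the following property. For every $N\ge2$ there are a matrix $\Sigma_N\in M_N(\mathbb ZF)$, invertible modulo $I$, and a family $\rho^N\colon D^{2N^2}\to\operatorname{Hom}(F,U(N))$, such that:*

1. *no $\rho^N_z$ has a nonzero fixed vector;*
2. *for $z\in\partial D^{2N^2}$ we have $\rho^N_z(I)=0$ and $\rho^N_z(\Sigma_N)=\sigma_{N^2}(z)$.*

*Proof.* Identify $D^{2N^2}$ with $\{z\in M_N(\mathbb C)\mid\sum|z_{jk}|^2\le1\}$. These matrices have operator norm at most one. Let $E_{jk}$ be the matrix units, and let $\nu=\sum_{j<N}E_{j+1,j}$ be the shift. Define $\rho^N_z$ by
$$x_0\mapsto i,\quad x_1\mapsto u(\operatorname{Re}\nu),\quad x_2\mapsto u(\operatorname{Im}\nu),\quad x_3\mapsto u(\operatorname{Re}z),\quad x_4\mapsto u(\operatorname{Im}z).$$
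The value on $x_0$ gives (1).

In $\mathbb ZF$ put $y_j=x_j+x_j^{-1}$, $\xi=y_1+x_0y_2$ and $\zeta=y_3+x_0y_4$. Then $\rho^N_z$ sends $\xi,\bar\xi,\zeta,\bar\zeta$ to $\nu,\nu^*,z,z^*$. For $1\le j,k\le N$ define
$$\mathsf E^N_{jk}=\xi^{j-1}\,\bar\xi^{N-1}(1-\bar\xi\xi)\,\xi^{N-1}(1-\xi\bar\xi)\,\bar\xi^{k-1}.$$
Under $\rho^{N'}_z$, the element $1-\xi\bar\xi$ becomes the projection onto the first basis vector, and $1-\bar\xi\xi$ becomes the projection onto the last. The $(N-1)$st power of the shift takes the first basis vector to the last only when $N'=N$. Hence $\rho^{N'}_z(\mathsf E^N_{jk})$ equals $E_{jk}$ if $N'=N$, and is zero otherwise.

It follows that $\sum_l\mathsf E^N_{lj}\,\zeta\,\mathsf E^N_{kl}$ is sent to the scalar $z_{jk}$ if $N'=N$, and to zero otherwise. Its conjugate gives $\bar z_{jk}$ in the same way. By taking sums and products, we can compute from any $P\in M_N(\mathcal O_{N^2})$ an element $\widehat P\in\mathbb ZF$ with
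$$\rho^N_z(\widehat P)=P(z),\qquad\rho^{N'}_z(\widehat P)=0\quad(N'\ne N).$$

View $\sigma_{N^2}-1$ and $\sigma'_{N^2}-1$ as $N\times N$ arrays of $N\times N$ blocks. Apply $P\mapsto\widehat P$ to each block and add the identity matrix, obtaining $\Sigma_N,\Sigma'_N\in M_N(\mathbb ZF)$. Under $\rho^N_z$ these become $\sigma_{N^2}(z)$ and $\sigma'_{N^2}(z)$. Under $\rho^{N'}_z$ with $N'\ne N$, both become the identity.

Let $I$ be generated by the entries of $\Sigma_N\Sigma'_N-1$ and $\Sigma'_N\Sigma_N-1$ for all $N\ge2$. This ideal is recursively enumerable. Every $\rho^{N'}_z$ with $z$ in the boundary sphere kills all its generators, which proves (2). ∎

### 4.3. A finitely presented overgroup

Put $R=\mathbb ZF/I$ and $H_r=R^r\rtimes F$. We use Higman's theorem [Hi]: *there is a finitely presented group $U_0$ containing a copy of every finitely generated, recursively presented group.*

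**Lemma 4.3.** *There is a finitely presented perfect group $U$ such that every $H_r$ embeds in $K=U\times F$, compatibly with the projections to $F$.*

*Proof.* The group $H_r$ is generated by $F$ and a basis of $R^r$. Its relations say that the $F$-conjugates of the basis elements commute, and that $I$ annihilates each basis element. These relations are recursively enumerable, so $H_r$ embeds in $U_0$.

If the $u_j$ generate $U_0$, then $U_0*\langle b\rangle$ is generated by the infinite order elements $b$ and $bu_j$. For each of these in turn, amalgamate with a copy of $SL_3(\mathbb Z)$, identifying that element with an elementary matrix. The resulting group $U$ is finitely presented and contains $U_0$. It is generated by perfect subgroups, so it is perfect. Now pair an embedding $H_r\to U$ with the projection $H_r\to F$. ∎

## Chapter 5. Manifolds that remain distinct after stabilisation

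We associate a complex to each generating tuple of $R^r$, compute its twisted cohomology, and deduce Theorem 1.1.

### 5.1. The complexes $X_{\mathbf b}$

**Construction 5.1.** Fix a finite presentation complex $Y$ for $K$, and put $c=\chi(Y)+4$. Let $B=Y\vee C$, with $C$ and $\omega$ as in Construction 2.3. For $h\in K$ define $[h,\omega]\in\pi_{q-1}(B)$ to be $h\omega h^{-1}\omega^{-1}$ if $q=2$, and $(h-1)\omega$ if $q\ge3$.

Fix $r\ge1$ and write $Q=R^r$ and $H=Q\rtimes F\le K$. For a tuple $\mathbf b=(b_1,\dots,b_L)$ generating the module $Q$, put
$$X_{\mathbf b}=X\big([x_0,\omega],\dots,[x_4,\omega],[b_1,\omega],\dots,[b_L,\omega]\big).$$
Let $M_{\mathbf b}$ be the corresponding manifold from Construction 2.1.

The elements $h$ for which $[h,\omega]$ dies in $X_{\mathbf b}$ form a subgroup, namely the stabiliser of $\omega$. This subgroup contains $H$. Lemma 2.2 therefore gives
$$M_{(\mathbf b,\mathbf b')}\cong M_{\mathbf b}\#W_l\quad\text{for every }\mathbf b'\in Q^l.\tag{5.1}$$
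Moreover $\pi=\pi_1(X_{\mathbf b})$ does not depend on $\mathbf b$. It is $K$ for $q\ge3$. For $q=2$ it is the HNN extension
$$\langle K,\omega\mid[h,\omega]=1\text{ for }h\in H\rangle.$$
Let $\kappa$ be the kernel of the map $\pi\to F$ that kills $U$ and, if $q=2$, also kills $\omega$.

**Lemma 5.2.** *The subgroup $\kappa$ is characteristic.*

*Proof.* The normal closure of $U$ is perfect. The quotient by it is $F$ for $q\ge3$ and $F\times\mathbb Z$ for $q=2$. Neither group has a nontrivial perfect subgroup, so this normal closure is the largest perfect subgroup of $\pi$. The group $\kappa$ is the preimage of the centre of the quotient. ∎

### 5.2. Twisted cohomology

Put $k=4$ for $q\le3$ and $k=5$ for $q\ge4$.

**Proposition 5.3.** *Let $V$ be an $m$-dimensional unitary representation of $F=\pi/\kappa$ with $V^F=0$. Then $\dim H^i(X_{\mathbf b};V)$ depends only on $i,q,m,L$. There is a decomposition*
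$$H^q(X_{\mathbf b};V)=E'\oplus E''\oplus V^L,\qquad\dim E'=c_qm,\quad\dim E''=km,$$
*in which*
$$A(X_{\mathbf b};V)=0\oplus E''\oplus\{(\phi(b_i))_i\mid\phi\in\operatorname{Hom}_{\mathbb ZF}(Q,V)\}.$$
*For a family of such representations, the first formula is a decomposition of vector bundles.*

*Proof.* Write $X=X_{\mathbf b}$. Since $U$ is perfect and $V^F=0$, the Künneth formula gives $H^2(K;V)=0$ and $H^1(K;V)=H^1(F;V)$. The latter has dimension $4m$. Thus the twisted Betti numbers of $Y$ are $0$, $4m$ and $cm$. In particular $c\ge0$.

The cellular cochain complex splits as $C^*(Y;V)\oplus C^*(X,Y;V)$. For $q\ge3$ this is clear from the attaching maps. For $q=2$ it holds because $\omega$ acts trivially on $V$, so that a crossed homomorphism $\psi$ on the free group satisfies $\psi([h,\omega])=(h-1)\psi(\omega)$.

For $q\le3$, the second summand lies in degrees $q-1$ and $q$, where it is
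$$V\to V^5\oplus V^L,\qquad v\mapsto\big(((x_j-1)v)_j,\,0\big).$$
This map is injective. For $q\ge4$, the second summand has zero differential and equals $V^5\oplus V^L$ in degree $q$. Let $E'=H^q(Y;V)$, and let $E''$ be $V^5$ modulo coboundaries. This proves everything except the formula for $A(X;V)$.

*Claim.* The space $A(X;V)$ consists of the classes of the cochains
$$\big((\psi(x_j))_j,(\psi(b_i))_i\big)\in V^5\oplus V^L,$$
where $\psi\colon H\to V$ runs over the crossed homomorphisms.

Suppose first that $q\ge3$, and let $I_H$ be the augmentation ideal of $\mathbb ZH$. By Construction 2.3, the attaching maps generate a submodule isomorphic to $\mathbb ZK\cdot I_H\cong\mathbb ZK\otimes_{\mathbb ZH}I_H$. Homomorphisms $\phi$ from this module to $V$ correspond to crossed homomorphisms by $\psi(h)=\phi(h-1)$. The claim follows from Lemma 3.1.

Now suppose that $q=2$. Then $A(X;V)$ is the image of $H^2(\pi;V)$, since $B\pi$ can be built from $X$ by attaching cells of dimension at least three. Let $\Gamma$ be a wedge of $5+L$ circles, mapped to $Y$ by the $x_j$ and $b_i$. We have
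$$X=Y\cup_{\Gamma\times *}(\Gamma\times S^1),\qquad B\pi\simeq BK\cup_{BH\times*}(BH\times S^1).$$
The second space is the usual graph of spaces for the HNN extension. It is aspherical because $H\to K$ is injective. Choose $BK\supseteq Y$ and $BH\supseteq\Gamma$ compatibly, so that it contains $X$.

Since $H^2(K;V)=0$, every class in $H^2(\pi;V)$ comes from $H^2(B\pi,BK;V)=H^1(H;V)$. The restriction from this group to $H^2(X,Y;V)=H^1(\Gamma;V)$ evaluates a crossed homomorphism on the generators. This proves the claim.

Finally, $Q$ acts trivially on $V$ and $F$ is free. A crossed homomorphism on $Q\rtimes F$ is therefore given by arbitrary values on the $x_j$, together with an arbitrary module homomorphism $Q\to V$. This gives the stated formula. ∎

### 5.3. Proof of Theorem 1.1

Put $r=s+1+c_q$. Let $\boldsymbol\mu=(\mu_1,\dots,\mu_r)$ be the standard basis of $Q=R^r$, and define $M=M_{\boldsymbol\mu}\#W_6$. Given $g\ge0$, put $N=r+6+g$ and
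$$\mathbf b^d=\Sigma_N^d\,(\mu_1,\dots,\mu_r,0,\dots,0)^T\in Q^N,\qquad M_g^d=M_{\mathbf b^d}.$$
Each $\mathbf b^d$ generates $Q$, because $\Sigma_N$ is invertible over $R$. By (5.1) we have $M_g^0\cong M\#W_g$ and
$$M_g^d\#W_r\cong M_{(\mathbf b^d,\boldsymbol\mu)}\cong M_{\boldsymbol\mu}\#W_N.$$
This proves (2). Statement (3) follows from Lemma 2.4, since $\dim B=q-2$ for $q\ge4$.

For (1), let $X_d$ be the complex associated with $\mathbf b^d$ followed by $s$ zeros. The boundary of its thickening is $M_g^d\#W_s$. We apply Corollary 3.4 with the subgroup $\kappa$ of Lemma 5.2 and with
$$m=N,\quad n=N^2,\quad a=(k+r)N,\quad e=(c_q+k+N+s)N.$$
Here $a<n\le e$ and $e-a=(N-1)N<n$, as required.

For a representation $V$ of $F$, evaluation on the basis gives
$$\operatorname{Hom}_{\mathbb ZF}(Q,V)=\{v\in V\mid Iv=0\}^r.$$
Evaluation on the generating tuple $\mathbf b^d$ is injective. By Proposition 5.3, a family of $N$-dimensional representations of $F$ is thus admissible exactly when $V_z^F=0$ for all $z\in D$ and $\rho_z(I)=0$ for all $z\in\partial D$. This condition is independent of $d$.

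Let $\rho$ be admissible, and trivialise $E'$ and $E''$ over $D$. Then
$$H^q(X_d;V_z)=E'\oplus E''\oplus V_z^N\oplus V_z^s,$$
and for $z\in\partial D$ we have
$$A(X_d;V_z)=0\oplus E''\oplus\rho_z(\Sigma_N)^d(V_z^r\oplus0)\oplus0.$$
So we may take $\gamma_\rho(z)=1\oplus1\oplus\rho_z(\Sigma_N)\oplus1$.

By Proposition 4.2, the family $\rho^N$ is admissible, and $\gamma_{\rho^N}$ is a stabilisation of $\sigma_{N^2}$. It is essential by Lemma 4.1. Corollary 3.4 now gives (1). For $q\ge3$ the fundamental group is always $K$, which proves the last assertion. ∎

**Remark 5.4.** The subgroups $\mathcal G(X_d)$ also distinguish the complexes $X_d$ themselves. For $q=2$ this gives one finitely presented group over which cancellation of finite 2-complexes fails at every level. In [Ni, Theorem B] the group depends on the level.

## Chapter 6. Abelian fundamental groups

Section 6.1 applies the same invariant with one-dimensional representations. Section 6.2 uses a determinant instead.

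### 6.1. Proof of Theorem 1.3

Put $r=s+1$ and $n=s+3$. Let $\pi$ be free abelian on $x_0,\dots,x_{2n},t_1,t_2,t_3$, so that its rank is $2s+10$. In $\mathbb Z\pi$ define
$$y_j=x_j+x_j^{-1},\qquad\zeta_j=y_{2j-1}+x_0y_{2j},\qquad f=\sum_{j=1}^n\zeta_j\bar\zeta_j-1,$$
and put $\mu_l=(t_1-1)^l(t_2-1)^{r-l}$ for $1\le l\le r$. Let $J$ be the ideal $(f,\mu_1,\dots,\mu_r)$.

The matrix $\Sigma=\sigma_n(\zeta,\bar\zeta)$ is invertible modulo $f$. Hence $J$ is also generated by $f$ and the entries $b_1^d,\dots,b_n^d$ of $\Sigma^d(\mu_1,\dots,\mu_r,0,0)^T$.

Let $Y$ be the 2-skeleton of the torus $B\pi$, and put $B=Y\vee C$ and $\omega'=(t_3-1)\omega$. The element $\omega'$ generates a free submodule, so $J\omega'\cong J$. Define
$$M^d=M(f\omega',b_1^d\omega',\dots,b_n^d\omega').$$
Two applications of Lemma 2.2 give
$$M^d\#W_r\cong M(f\omega',\mu_1\omega',\dots,\mu_r\omega')\#W_n,$$
which is independent of $d$. The assertion about forms follows from Lemma 2.4.

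Let $X_d$ be the complex defining $M^d$, with $s$ trivially attached $q$-cells added. We apply Corollary 3.4 with $m=1$, $\kappa=1$, $a=r+1$ and $e=1+n+s$. Note that $a=e-a=n-1$.

By Lemma 2.2, the twisted Betti numbers of $X_d$ do not depend on $d$. There are exactly $e$ cells of dimension $q$. So when $\dim H^q=e$ there are no nonzero coboundaries in that degree, and Lemma 3.1 identifies $A(X_d;V_z)$ with $\operatorname{Hom}_{\mathbb Z\pi}(J,V_z)$. Admissibility is therefore independent of $d$.

Suppose that $\rho$ is admissible and $z\in\partial D$. Since $a=r+1$, a homomorphism $\phi\colon J\to V_z$ can take arbitrary values on $f,\mu_1,\dots,\mu_r$. The identity $\rho_z(f)\phi(\mu_1)=\rho_z(\mu_1)\phi(f)$ then forces $\rho_z(f)=0$. Thus $\rho_z(\Sigma)$ is invertible, and
$$A(X_d;V_z)=\mathbb C\oplus\rho_z(\Sigma)^d(\mathbb C^r\oplus0)\oplus0.$$
We take $\gamma_\rho=1\oplus\rho(\Sigma)\oplus1$.

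It remains to find an admissible family with $\gamma_\rho$ essential. For $z$ in the unit ball of $\mathbb C^n$, define $\rho_z$ by
$$x_0\mapsto i,\quad x_{2j-1}\mapsto u(\operatorname{Re}z_j),\quad x_{2j}\mapsto u(\operatorname{Im}z_j),\quad t_1,t_2,t_3\mapsto1.$$
Then $\rho_z(f)=|z|^2-1$ and $\rho_z(\Sigma)=\sigma_n(z)$.

The cochain complex of a torus is exact at every nontrivial character. Hence $H^0=0$, and the twisted Betti numbers of $Y$ are constant. The coboundary into degree $q$ vanishes because $\rho_z(t_3-1)=0$. This verifies conditions (1) and (2) of Definition 3.2.

For condition (3), let $|z|=1$. We must show that $\rho_z$ kills every coefficient in a relation $\lambda_0f+\sum_l\lambda_l\mu_l=0$.

- Setting $t_1=t_2=1$ gives $\lambda_0|_{t_1=t_2=1}\cdot f=0$ in a domain. Since $f\neq0$, we get $\rho_z(\lambda_0)=0$.
- Specialise instead all variables except $t_1,t_2$ by $\rho_z$. The term containing $f$ disappears. The degree $r$ part of the Taylor expansion at $t_1=t_2=1$ reads $\sum_l\rho_z(\lambda_l)\mu_l=0$, so every $\rho_z(\lambda_l)$ vanishes.

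Thus $\rho$ is admissible. Lemma 4.1 and Corollary 3.4 complete the proof. ∎

### 6.2. Proof of Theorem 1.4

Put $\ell=2p$, $\Lambda=\mathbb Z[t^{\pm1}]$ and
$$B=S^1\vee(S^2\cup_\ell e^3)\vee S^{q-2}.$$
Let $\omega\in\pi_{q-1}(B)$ be the Whitehead product of the inclusions of $S^2$ and $S^{q-2}$. Then $\ell\omega=0$.

The element $u_d=p+(p+1)t^d$ reduces to $1$ modulo $2$ and to $t^d$ modulo $p$, so it is a unit modulo $\ell$. Put $X_d=X(u_d\omega)$ and $M^d=M(u_d\omega)$. The elements $u_d\omega$ all generate the same submodule, so Lemma 2.2 gives $M^d\#W_1\cong M^0\#W_1$. The groups $\pi_1$ and $H_2$ are those of $B$, and the forms are hyperbolic by Lemma 2.4.

**A cup product.** Consider the classes
$$x\in H^2(X_d;\mathbb Z/\ell),\qquad y\in H^{q-2}(X_d;\Lambda),\qquad w_d\in H^q(X_d;\Lambda)$$
dual to $S^2$, to $S^{q-2}$ and to the top cell. The class $x$ generates its group $\mathbb Z/\ell$. The second group is $\Lambda y$, plus a torsion summand dual to $e^3$ when $q=5$.

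Since $u_0\omega=\omega$, the complex $X_0$ contains $S^2\times S^{q-2}$, and restriction to this subcomplex is an isomorphism on $H^q(-;\Lambda/\ell)$. Hence $x\cup y\equiv\pm w_0$ modulo $\ell$, and $x$ annihilates the torsion summand. The identity of $B$ extends to a map $X_d\to X_0$ that multiplies the top cell by $u_d$. So $x$ also annihilates the torsion summand in $X_d$, and
$$x\cup y\equiv\pm u_dw_d\pmod\ell.\tag{6.1}$$

Pull these classes back to $M^d$, which has the same cohomology as $X_d$ below degree $q$. The class $w_d$ is dual to the belt sphere. By Lemma 2.4 it belongs to a hyperbolic basis $(w_d,w'_d)$ of $H^q(M^d;\Lambda)$. Since $H^q(M^d;\Lambda)/\ell$ injects into $H^q(M^d;\Lambda/\ell)$, we may read (6.1) in this basis.

**A determinant.** Let $f\colon M^d\to M^{d'}$ be a homotopy equivalence inducing $t\mapsto t^\delta$, where $\delta=\pm1$. Let $\theta$ be the corresponding automorphism of $\Lambda$. Then $f^*$ is $\theta$-semilinear. We have $f^*x=\beta x$ with $\beta\in(\mathbb Z/\ell)^\times$, and $f^*y=\pm t^jy$ modulo torsion for some $j$. Write
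$$f^*w_{d'}=P_{11}w_d+P_{12}w'_d,\qquad f^*w'_{d'}=P_{21}w_d+P_{22}w'_d,$$
with $P\in GL_2(\Lambda)$. By (6.1), modulo $\ell$ we have
$$P_{12}\equiv0,\qquad P_{11}\equiv\pm\beta\,t^ju_d\,\theta(u_{d'})^{-1}.$$
Since $f^*$ preserves the form up to sign and $\theta$, we also have $P_{11}\bar P_{22}+\varepsilon P_{12}\bar P_{21}=\pm1$. Therefore
$$\det P\equiv\pm P_{11}\bar P_{11}^{-1}\pmod\ell.$$
This equals $t^{2j}$ modulo $2$, and $\pm t^{2(j+d-\delta d')}$ modulo $p$. But $\det P$ is a unit of $\Lambda$, so it is a signed monomial. The two exponents agree, and hence $d=\delta d'$. As $d,d'\ge0$, we conclude that $d=d'$.

**Connected sums.** For $d=0$ all other handles can be attached away from the 1-handle, so $M^0\cong N\#(S^1\times S^{2q-1})$ with $N$ simply connected.

Conversely, suppose that $M^d\simeq N\#(S^1\times S^{2q-1})$. Then $N$ is simply connected. Reflecting both factors of $S^1\times S^{2q-1}$ preserves orientation, so this map can be isotoped to fix a disc and then extended over $N$. Thus $M^d$ has a self-equivalence with $\delta=-1$. The calculation above gives $d=-d$, so $d=0$. ∎

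## References

[CCP] A. Conway, D. Crowley, M. Powell, *Infinite homotopy stable class for 4-manifolds with boundary*, arXiv:2210.00927.

[CCPS] A. Conway, D. Crowley, M. Powell, J. Sixt, *Stably diffeomorphic manifolds and the realisation of modified surgery obstructions*, arXiv:2109.05632.

[CS] D. Crowley, J. Sixt, *Stably diffeomorphic manifolds and $l_{2q+1}(\mathbb Z[\pi])$*, arXiv:0808.2008.

[Ev] M. J. Evans, *Nielsen equivalence classes and stability graphs of finitely generated groups*, in Ischia Group Theory 2006, World Scientific, 2007.

[HK] I. Hambleton, M. Kreck, *Cancellation of hyperbolic forms and topological four-manifolds*, J. Reine Angew. Math. 443 (1993).

[HaN] I. Hambleton, J. Nicholson, *Four-manifolds, two-complexes and the quadratic bias invariant*, arXiv:2412.15089.

[Hi] G. Higman, *Subgroups of finitely presented groups*, Proc. Roy. Soc. London Ser. A 262 (1961).

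[HoN] T. Hofmann, J. Nicholson, *Second homotopy modules and infinite homotopy stable classes of four-manifolds*, arXiv:2611.31642.

[Kr] M. Kreck, *Surgery and duality*, Ann. of Math. 149 (1999).

[KS] M. Kreck, J. A. Schafer, *Classification and stable classification of manifolds: some examples*, Comment. Math. Helv. 59 (1984).

[Lu] G. Lusztig, *Novikov's higher signature and families of elliptic operators*, J. Differential Geom. 7 (1972).

[Me] W. Metzler, *Über den Homotopietyp zweidimensionaler CW-Komplexe und Elementartransformationen bei Darstellungen von Gruppen durch Erzeugende und definierende Relationen*, J. Reine Angew. Math. 285 (1976).

[Ne] B. H. Neumann, *Some remarks on infinite groups*, J. London Math. Soc. 12 (1937).

[Ni] J. Nicholson, *Stably free modules and the unstable classification of 2-complexes*, arXiv:2108.02220.

[Su] A. A. Suslin, *On stably free modules*, Math. USSR Sbornik 31 (1977).

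[Sw] R. G. Swan, *Vector bundles and projective modules*, Trans. Amer. Math. Soc. 105 (1962).
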